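\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\bw}{\mathbf w}
\newcommand{\tX}{\widetilde X}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Zeta functions at zero for geodesics on flat surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C30, 32G15, 37D40}
\keywords{Translation surfaces, geodesic currents, Poincar\'e series, Ruelle zeta function}

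\begin{document}

\begin{abstract}
We find the asymptotics at $s=0$ of the Poincar\'e series and the Ruelle zeta function of every translation surface, and prove analogous results for ergodic filling geodesic currents. The Poincar\'e series tends to the reciprocal of the Euler characteristic, as it does in negative curvature. The zeta function is governed by the variance of straight lines in homology, and its order at zero is not topological.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed oriented surface of genus $g\ge2$, with Euler characteristic $\chi=2-2g$ and fundamental group $\Gamma$. A negatively curved metric on $X$ gives a distance $d$ on the universal cover $\tX$ and a length $\ell(\gamma)$ for each conjugacy class in $\Gamma$. Counting problems for geodesics are controlled by the Poincar\'e series and the Ruelle zeta function,
\begin{equation}\label{eq.def}
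\eta_{x,y}(s)=\sum_{\gamma\in\Gamma}e^{-sd(x,\gamma y)}\quad\text{and}\quad\zeta(s)=\prod_{[\gamma]\text{ primitive}}\big(1-e^{-s\ell(\gamma)}\big).
\end{equation}
Both converge when $\re s$ is large and extend meromorphically to $\mathbb C$ \cite{GLP,DR}. At $s=0$ they detect the topology of $X$. In curvature $-1$ we have $\zeta(s)\sim-(2\pi s)^{2g-2}$, see Fried \cite{Fried}. In variable curvature, Dyatlov and Zworski \cite{DZ} proved that $\zeta$ still vanishes to order $2g-2$, and Dang and Rivi\`ere \cite{DR} proved that $\eta_{x,y}(0)=1/\chi$ for distinct points of $X$. There are versions for surfaces with boundary \cite{Hadfield,Chaubet}, for twisted zeta functions \cite{HT}, and a combinatorial analogue \cite{BCDS}.

The proofs in variable curvature use the resonances of a smooth uniformly hyperbolic flow. In this work we ask what remains of these theorems when there is no such flow, and in particular when the curvature is concentrated at cone points.

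\subsection{Translation surfaces}
Let $\omega$ be a non-zero holomorphic one-form on $X$. It defines a flat metric with cone singularities at its zeros. The definitions \eqref{eq.def} make sense for this metric: $\eta_{x,y}$ is a sum over all local geodesics between two points, and $\zeta$ is a product over oriented primitive closed geodesics in which each cylinder of parallel geodesics is counted once.

Colognese and Pollicott \cite{ColP1,ColP2} continued the Poincar\'e series of saddle connection paths to $\re s>0$ and obtained counting asymptotics for paths and closed geodesics. Cantrell and Pollicott \cite{CP} deduced central limit and large deviation theorems by perturbing the first pole, and Cantrell \cite{Cantrell} has since proved a local limit theorem. The point $s=0$ lies on the boundary of the region reached by these methods. We show that the theorem of Dang and Rivi\`ere nevertheless survives. Throughout the paper, $s\to0$ means that $s$ decreases to $0$ through the reals.

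\begin{theorem}\label{thm.eta}
Let $(X,\omega)$ be any translation surface of genus $g\ge2$ and let $x,y\in\tX$. Then $\eta_{x,y}$ extends meromorphically to $\re s>0$ and
\[
\lim_{s\to0}\eta_{x,y}(s)=\frac1\chi .
\]
\end{theorem}

In particular, if there are $k$ singularities, the series $\sum_pe^{-s\ell(p)}$ over the non-empty saddle connection paths from a given singularity, which is the one studied in \cite{CP}, tends to $k/\chi-1$.

\begin{example}
For the L-shaped surface made of three unit squares, with $x=y$ the singularity, a direct count gives $\eta_{x,x}=\vartheta/(3-2\vartheta)$, where $\vartheta(s)=\sum_{z\in\Z^2}e^{-s|z|}$. This tends to $-1/2$. It has branch points on the imaginary axis, so there is no meromorphic extension to $\mathbb C$.
\end{example}

The zeta function behaves differently. Let $dm=d\!\Area\,d\theta$ be the measure on unit tangent vectors. Represent the classes in $H^1(X,\R)$, linearly, by smooth closed forms that are bounded in the flat metric, with $\re\omega$ and $\im\omega$ representing themselves. For such a form $h$, let $h_T(v)$ be its integral along the straight segment of length $T$ that starts at $v$. We define the quadratic form
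\begin{equation}\label{eq.V}
V_s(h)=\frac{s^3}2\int_0^\infty e^{-sT}\Big(\int h_T^2\,dm\Big)\,dT .
\end{equation}
This measures the mean square of $h_T/T$ at times $T\approx1/s$. Let $H_0=\{h:\int_Xh\wedge\omega=0\}$, a symplectic subspace of dimension $2g-2$. Determinants of quadratic forms on $H^1(X,\R)$ and $H_0$ are taken in a symplectic basis.

\begin{theorem}\label{thm.zeta}
For every translation surface of genus $g\ge2$, the function $\zeta$ extends holomorphically to $\re s>0$ and
\[
\zeta(s)\sim\frac{2\pi\chi}{\Area(X)}\,\frac{\det(V_s|_{H_0})}{s^2}\qquad\text{as }s\to0 .
\]
\end{theorem}

The growth of $h_T$ for $h\in H_0$ is the deviation phenomenon of Zorich \cite{Zorich} and Forni \cite{Forni}. Theorem \ref{thm.zeta} shows that the zeta function at zero records its mean square version. As a consequence the theorem of Dyatlov and Zworski fails for flat surfaces, and it fails in both directions.

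\begin{corollary}\label{cor.order}\
\begin{enumerate}
\item Suppose that $\int_\gamma\omega\ne0$ for every non-zero $\gamma\in H_1(X,\Z)$. Then there is $c>0$ with $\zeta(s)\le-c\,s^{2g-4}$ for all small $s>0$. This applies to the regular octagon and to almost every surface in every stratum.
\item For the Eierlegende Wollmilchsau, which has genus $3$, we have $\zeta(s)=-s^{6+o(1)}$.
\end{enumerate}
\end{corollary}

Thus a typical zeta function in genus two does not vanish at zero. In the principal stratum in genus three, where $2g-2=4$, the order is at most $2$ almost everywhere and equals $6$ at a special surface. We do not determine the exact growth of $V_s$ for a general surface.

Our method does not use flatness in an essential way. Theorem \ref{thm.current} below gives the corresponding results for ergodic filling geodesic currents, with no regularity or mixing assumption. It recovers the order $2g-2$ of \cite{DZ} and shows where it comes from: in negative curvature the variance in homology grows linearly.

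\subsection{Ideas behind the proof}
The continuation in \cite{ColP1,CP} uses an idea of Hofbauer and Keller \cite{HK} to reduce an infinite matrix to a finite one. The size of this finite matrix tends to infinity as $s\to0$, so we use a different approximation. By Crofton's formula, flat length counts intersections with straight lines (compare \cite{Bonahon,DLR}). We replace the family of all lines by finitely many weighted closed geodesics.

For such a multicurve, the Poincar\'e series is an entry of the inverse of a finite symmetric matrix $L$, and the zeta function is essentially $\det L$. This is in the spirit of the formulas of Bass \cite{Bass} and Varchenko \cite{Varchenko}. As the multicurve gets finer, $L$ has no evident limit. The main step is to rewrite it, using the Gauss--Bonnet formula, in terms of a Markov operator. This operator describes a particle that follows a line for a time of order $1/s$ and then turns onto a line that crosses it. Its square has a kernel that is bounded uniformly in $s$ and in the multicurve, and the ergodic theorem identifies the limit of this kernel as $s\to0$.

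The paper is organised as follows:
\begin{enumerate}
\item Section \ref{sec.currents} introduces currents and the properties of them that we need;
\item Section \ref{sec.det} proves exact formulas for multicurves;
\item Section \ref{sec.limit} passes to the limit in these formulas; and,
\item Section \ref{sec.flat} verifies the hypotheses for all translation surfaces.
\end{enumerate}

\section{Geodesic currents}\label{sec.currents}

Give $X$ a background metric that is hyperbolic or comes from a translation structure. A \emph{line} is an oriented complete geodesic in $\tX$ that meets no singularity. A \emph{current} is a locally finite measure $\nu$ on lines that is invariant under $\Gamma$ and under reversal. We work in two settings.

\begin{enumerate}
\item[(E)] The background is hyperbolic. The current $\nu$ is ergodic for $\Gamma$, as a measure on oriented lines, and \emph{filling}: every line is crossed by a line in its support.
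\item[(T)] The background is a translation surface and $d\nu=\frac12\,d\theta\,dz$, where $\theta\in[0,2\pi)$ is the direction and $dz$ is transverse length.
\end{enumerate}

Let $d(x,y)$ be the mass of the lines that have $x$ on their left and $y$ on their right. Let $\ell(\gamma)=d(x,\gamma x)$ for $x$ on an axis of $\gamma$; this is the intersection number $i(\nu,\gamma)$. We define $\eta_{x,y}$ and $\zeta$ by \eqref{eq.def}.

Let $m$ be the measure on unit tangent vectors of $X$ that is locally the product of $2\nu$ with $d$-length along lines. Its total mass is $|m|=4i(\nu,\nu)$. Moving a vector forward through $d$-length $T$ defines, almost everywhere, a flow $\phi_T$ that preserves $m$. We define $h_T$ and $V_s$ as in \eqref{eq.V}, using this flow. In setting (T), Crofton's formula shows that all these objects are the ones in the introduction.

We say that $\nu$ has \emph{unbounded variance} if $\sup_T\int h_T^2\,dm=\infty$ for every non-zero $h\in H^1(X,\R)$.

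\begin{theorem}\label{thm.current}
Let $\nu$ be an ergodic filling current. Then $\zeta$ extends holomorphically, and $\eta_{x,y}$ meromorphically, to $\re s>0$, and $\eta_{x,y}(s)\to1/\chi$ as $s\to0$. If $\nu$ has unbounded variance then
\[
\zeta(s)\sim\frac{\chi}{4\,i(\nu,\nu)}\,\frac{\det V_s}{s^2}\qquad\text{as }s\to0 .
\]
\end{theorem}

\begin{remark}
Suppose that $\frac1{T|m|}\int h_T^2\,dm\to\Sigma(h)$ with $\Sigma$ positive definite. Then the theorem gives
\[
\zeta(s)\sim\chi\,|m|^{2g-1}\det(\Sigma/2)\,s^{2g-2}.
\]
This applies to the Liouville current of a negatively curved metric \cite{Otal}, whose flow is isomorphic to the geodesic flow by a map that moves points a bounded distance. There $|m|=2\pi\Area(X)$ and $\Sigma$ is the covariance in the central limit theorem for homology \cite{Ratner}. In curvature $-1$, $\Sigma$ is $2/\Area(X)$ times the Hodge form, and we recover $-(2\pi s)^{2g-2}$.
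\end{remark}

Fix a geodesic triangulation of $X$ whose vertices include any singularities. A \emph{chord} is an oriented geodesic segment in a triangle with both ends on its boundary. Chords form a compact metric space, on which $\nu$ induces a finite measure $\bar\nu$. For a vector $v$ whose line avoids the vertices, put
\[
\mu^\pm_{s,v}=s\sum_\sigma e^{-s\tau(\sigma)}\delta_\sigma .
\]
The sum is over the chords of this line ahead of ($+$) or behind ($-$) $v$, and $\tau(\sigma)$ is the $d$-length along the line from $v$ to $\sigma$. In setting (E) let $\mu_v=2\bar\nu/|m|$. In setting (T) let $\mu_v$ be transverse length on the chords in the direction of $v$, divided by $\Area(X)$. We use the following properties.

\begin{enumerate}
\item[(C1)] The measures $\bar\nu$ and $\mu_v$ give no mass to the chords through any given point, and $d$ is quasi-isometric to the background metric.
\item[(C2)] For $m$-almost every $v$ we have $\mu^\pm_{s,v}\to\mu_v$ weakly as $s\to0$.
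\item[(C3)] There are \emph{multicurves} $\nu_n$ with $\bar\nu_n\to\bar\nu$ weakly. Each consists of finitely many weighted primitive closed geodesics that avoid the vertices and have only transverse double points.
\end{enumerate}

We check these now in setting (E). There are no atoms, since the orbit of an atom would have full measure but would not contain its reverse. By Poincar\'e recurrence, almost every line through a point $x$ meets a second point of $\Gamma x$. There are only countably many such lines, so they have no mass. Hence $d$ is continuous. By filling and compactness, all geodesic segments of some fixed length have $d$-length bounded below. As $d$ is additive along geodesics, (C1) follows. Property (C2) is Birkhoff's theorem.

Property (C3) comes from the density of weighted closed geodesics \cite{Bonahon}, once the vertices are chosen off all closed geodesics. If there is a triple point, push one strand off it. The resulting small geodesic curvature can be confined to arcs without crossings and removed by a small conformal change of metric near those arcs. These changes are made after $\nu_n$ is chosen and can be arbitrarily small. They affect none of the limits below and we suppress them.

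In both settings, (C1) and (C3) have the following consequences. A segment of a line with $d$-length $T$ contains $O(1+T)$ chords. The largest weight in $\nu_n$ tends to $0$. The objects $d_n,m_n$ attached to $\nu_n$ satisfy
\begin{equation}\label{eq.approx}
|d_n-d|\le\epsilon_n(1+d)\ \text{ with }\epsilon_n\to0,\qquad m_n\to m\ \text{ weakly}.
\end{equation}
Indeed, $d_n\to d$ uniformly on each triangle, and we can add along geodesics. In particular, for large $n$ the lifts of $\nu_n$ cut $\tX$ into bounded pieces.

\section{Determinants for multicurves}\label{sec.det}

In this section we fix one such multicurve and drop the index $n$. In setting (T) we round off the cone points, away from the curves. Thus the background is smooth and non-positively curved.

\subsection{Preliminaries}
We call the unoriented lifts of the curves \emph{walls}. They cut $\tX$ into convex polygons, which we call \emph{regions} $r$. Their sides are \emph{edges} $e$ and their vertices are \emph{crossings} $p$. Write $|r|$ for the number of sides of $r$.

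Attach to each curve $c$, and to its walls and edges, a number $q_c\in(0,1)$, and put $t_c=(1-q_c)/(1+q_c)$. The two walls at a crossing are denoted $k,k'$ and their parameters $q,t$ and $q',t'$. Let $Z(r,r')$ be the product of $q_k$ over the walls $k$ that separate $r$ from $r'$. This is the Varchenko matrix. Put
\[
Z_k=\begin{pmatrix}1&q_k\\q_k&1\end{pmatrix},\qquad E_k=Z_k^{-1}-\tfrac12 .
\]
These matrices act on the two regions along an edge of $k$, and their tensor products act on the four regions at a crossing. Define
\begin{equation}\label{eq.L}
L=\sum_pZ_k^{-1}\otimes Z_{k'}^{-1}-\sum_eZ_k^{-1}+1=\sum_pE_k\otimes E_{k'}+\operatorname{diag}\Big(1-\frac{|r|}4\Big).
\end{equation}
The two expressions agree because each edge has two ends. Local formulas like the next one are known for cube complexes \cite{OS} and hyperplane arrangements \cite{EbM}.

\begin{lemma}\label{lem.inverse}
We have $LZ=1$.
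\end{lemma}

\begin{proof}
Fix a region $y$. Among the regions at an edge or crossing, let $y'$ be the one on the same side as $y$ of the walls through it. The restriction of $Z(\cdot,y)$ to these regions is $Z(y',y)$ times the $y'$ column of $Z_k$ or $Z_k\otimes Z_{k'}$. The corresponding inverse therefore maps it to $Z(y',y)\delta_{y'}$.

Call a side of $r$ hidden if its wall does not separate $r$ from $y$. Then
\[
LZ(r,y)=Z(r,y)\big(\#\{\text{corners between two hidden sides}\}-\#\{\text{hidden sides}\}+1\big).
\]
If $y=r$ the bracket is $1$. Otherwise, by convexity, the hidden sides form a non-empty proper arc of $\partial r$, and the bracket is $0$.
\end{proof}

From now on $L$ denotes the finite symmetric matrix induced on the regions of $X$. When the series converges, $L^{-1}(r,r')=\sum_\gamma Z(r,\gamma r')$.

\subsection{The zeta function as a determinant}
Write $q(\gamma)=\prod_cq_c^{\,i(c,\gamma)}$ and define
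\begin{equation}\label{eq.zetaq}
\zeta_q=\det L\cdot\prod_e(1-q_e^2)\cdot\prod_c(1-q(c))^{-2},
\end{equation}
with products over the unoriented edges and curves in $X$.

\begin{proposition}\label{prop.bass}
If $\sum_\gamma Z(r,\gamma r)<\infty$ then $\zeta_q=\prod_{[\gamma]\text{ primitive}}(1-q(\gamma))$.
\end{proposition}

\begin{proof}
Both sides tend to $1$ as the $q_c$ tend to $0$, so we compare logarithmic derivatives. Fix $c$, and write $q=q_c$ and $\partial_c=-q\,\partial/\partial q$. Then
\begin{equation}\label{eq.dE}
(\partial_cE_k)Z_k=\frac1{1-q^2}\begin{pmatrix}-q^2&q\\q&-q^2\end{pmatrix}
\end{equation}
for each lift $k$ of $c$. By \eqref{eq.L}, $\partial_cL=\sum_k\partial_cE_k\otimes L_k$, where $L_k=\sum_{p\in k}Z_{k'}^{-1}-1$ acts on the edges of $k$.

Let $e^\pm$ be the regions along an edge $e\subset k$. Call the two walls that cross $k$ at the ends of $e$ its end walls, and let $n(e,y)$ be the number of them that separate $e$ from $y$. Applying $L_k$ as in Lemma \ref{lem.inverse}, we find that $\partial_c\log\det L=\tr(\partial_cL\cdot L^{-1})$ is the sum of
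\[
S(e,\gamma)=\sum_{\epsilon,\epsilon'=\pm}\partial_cE_k(\epsilon',\epsilon)\,Z(e^\epsilon,\gamma e^{\epsilon'})\,\big(1-n(e,\gamma e^{\epsilon'})\big)
\]
over the $\Gamma$-orbits of pairs $(e,\gamma)$ with $e$ on a lift of $c$. Here $\Gamma$ acts on $\gamma$ by conjugation.

We have $S(e,1)=-\partial_c\log(1-q^2)$, which cancels the second factor of \eqref{eq.zetaq}. If $\gamma\ne1$ and $\gamma k=k$ then $n=1$ and $S=0$. Now suppose that $\gamma k\ne k$. The pair $(k,\gamma)$ has trivial stabiliser, so we must sum over all edges of $k$.

Call a point or edge $x$ of $k$ \emph{transverse} if $\gamma x$ and $\gamma^{-1}x$ lie on opposite sides of $k$. Let $\rho(e)$ be $q$ times the product of $q_{k'}$ over the walls $k'\ne k,\gamma k$ that separate $e$ from $\gamma e$. Let $n(e)$ be the number of end walls among these. By \eqref{eq.dE},
\[
S(e,\gamma)=\begin{cases}\rho(e)(1-n(e))+\delta(e)\,q^2\rho(e)/(1-q^2)&\text{if $e$ is transverse},\\-\delta(e)\,q\rho(e)/(1-q^2)&\text{otherwise},\end{cases}
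\]
where $\delta(e)=1$ if $\gamma k$ is an end wall of $e$ and $\delta(e)=0$ if not. Note that $\rho$ is summable along $k$. We make two observations.

(a) Let $e,e'$ be transverse edges that meet at $p=k\cap k'$. If $\gamma k'=k'$ then $\rho(e)=\rho(e')$ and $k'$ contributes to neither $n(e)$ nor $n(e')$. Otherwise $\gamma^{\pm1}p\notin k'$. Then $k'$ occurs in $\rho(e)$ exactly when it separates $e$ from $\gamma p$, and $\gamma k'$ occurs exactly when $k'$ separates $e$ from $\gamma^{-1}p$. So $\rho(e)=\rho(e')$ unless both of $\gamma^{\pm1}p$ lie on one side of $k'$, in which case the edge on that side has the larger value. In either case $p$ contributes $\min(\rho(e),\rho(e'))$ to $\sum\rho\,n$.

(b) For transverse $x$, let $y(x)$ be the point where $[\gamma^{-1}x,\gamma x]$ meets $k$. It is continuous in $x$, and $y(x)=x$ exactly when $x$ is on an axis of $\gamma$. By (a) and the convexity of half-planes, $\rho$ is non-decreasing at $x$ in the direction of $y(x)$, and does not change at $x$ if $y(x)=x$.

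\emph{Case 1: $k\cap\gamma k=\emptyset$.} Either no edge is transverse, and the sum is $0$, or all are. In the latter case $\rho$ cannot be monotone, so $k$ crosses an axis. The points of $k$ on axes form an interval. On the edges that meet it $\rho=q(\gamma)$, and $\rho$ decreases away from it. By (a) the sum telescopes to $(1+f(\gamma))q(\gamma)$, where $f(\gamma)$ is the number of walls preserved by $\gamma$. Conversely, every wall that crosses an axis is of this kind, because two angles of a triangle cannot add up to $\pi$.

\emph{Case 2: $k\cap\gamma k=\{p_1\}$.} Put $p_0=\gamma^{-1}p_1\in k$. The side of $\gamma x$ changes only at $p_0$, and that of $\gamma^{-1}x$ only at $p_1$. Since $\gamma$ preserves orientation, $\gamma k$ and $\gamma^{-1}k$ cross $k$ in opposite senses. So the transverse points form the two rays outside $[p_0,p_1]$. No axis crosses $k$, so by (b) $\rho$ decreases outwards along both rays.

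Let $e_0,e_1$ be the first edges of the rays from $p_0,p_1$. The wall $\gamma^{-1}k$ separates $e_0$ from $p_1$, and hence from $\gamma e_0$. Therefore $\sum\rho(1-n)$ telescopes to $0$ on the first ray and to $\rho(e_1)$ on the second. If $e$ is the other edge of $k$ at $p_1$, then $\rho(e_1)=q\rho(e)$, the extra wall being $\gamma^2k$. The two terms with $\delta=1$ thus add up to $-\rho(e_1)$, and the total is $0$.

If $\gamma$ is a positive power of a primitive element $\gamma_0$, its conjugacy class gives $i(c,\gamma_0)$ orbits of pairs $(k,\gamma)$ with $k$ crossing an axis. The terms with $\gamma\ne1$ therefore add up to $\partial_c\sum_{[\gamma_0]}(1+f(\gamma_0))\log(1-q(\gamma_0))$. Since $f(\gamma_0)$ is the number of oriented curves in the class $[\gamma_0]$, the terms involving $f$ cancel the last factor of \eqref{eq.zetaq}.
\end{proof}

\subsection{A Markov operator}
Let $\nu_c$ be the weight of $c$. From now on we take
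\[
t_c=\frac{s\nu_c}2,\qquad\text{that is,}\qquad q_c=\frac{2-s\nu_c}{2+s\nu_c}.
\]
For small weights $q_c$ is close to $e^{-s\nu_c}$, and this choice makes the identities below exact. We take $s>0$ with all $t_c<1$.

Orient the curves. At a crossing $p$, let $\theta_p\in(0,\pi)$ be the angle between the oriented walls and put $\alpha_p=1-2\theta_p/\pi$. Let $\epsilon,\epsilon'$ equal $1$ on the left of $k,k'$ and $-1$ on the right. Write a function $u$ on the four regions at $p$ as $u_0+u_1\epsilon+u_2\epsilon'+u_{12}\epsilon\epsilon'$.

Let $2\pi\kappa_r$ be the total curvature of $r$, so that $\kappa_r\le0$ and $\sum_r\kappa_r=\chi$. The corners with $\epsilon\epsilon'=-1$ have angle $\theta_p$, so the Gauss--Bonnet formula reads
\[
1-\frac{|r|}4=\kappa_r-\frac14\sum_{\text{corners of }r}\epsilon\epsilon'\alpha_p .
\]
As $E_k$ has eigenvalues $t/2$ and $1/(2t)$, the quadratic form of $L$ is $Q_1+Q_2$, where
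\begin{align}
Q_1(u)&=\sum_p\Big(\frac{t'}tu_1^2+\frac t{t'}u_2^2-2\alpha_pu_1u_2+\frac{u_{12}^2}{tt'}\Big),\notag\\
Q_2(u)&=\sum_r\kappa_ru(r)^2+\sum_p\big(tt'u_0^2-2\alpha_pu_0u_{12}\big).\label{eq.Q2}
\end{align}

We now express $Q_1$ through the motion along the curves. Let $\Omega$ be the set of unit vectors tangent to the curves at the $n_0$ crossings of $X$, four at each. For $v\in\Omega$, let $\nu_v$ be the weight of its curve and $\nu_v'$ the weight of the strand it crosses. Then $m(v)=2\nu_v\nu'_v$. Put $\cH=L^2(\Omega,m)$; kernels of operators on $\cH$ are taken with respect to $m$. Define
\[
\iota F(v)=F(-v),\qquad\Pi_\pm=\frac{1\pm\iota}2,\qquad PF(v)=\sum_{v'}\Big(1-\frac{\angle(v,v')}\pi\Big)F(v'),
\]
where $v'$ runs over the two vectors of the other strand at the same crossing. The operator $P$ is symmetric, is Markov, and commutes with $\iota$. On even functions it exchanges the two strands. On odd functions it exchanges them and multiplies by $\alpha_p$.

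Let $v_i$, $i\in\Z$, be the successive vectors of $\Omega$ along the oriented curve through $v=v_0$. Let $q_i',t_i'$ belong to the strand crossed at $v_i$, and let $e_i$ be the oriented edge from $v_{i-1}$ to $v_i$. For a function $G$ on oriented edges put
\[
AG(v)=\frac{G(e_1)+G(e_0)}2,\qquad DG(v)=\frac{G(e_1)-G(e_0)}{\nu'_v},\qquad J=A-\frac Ds .
\]
Then $G(e_0)=q_0'G(e_1)+(1-q_0')JG(v)$. Hence $J$ is invertible and $R_s=AJ^{-1}$ is the Markov operator
\begin{equation}\label{eq.R}
R_sF(v)=\frac{1-q'_0}2F(v)+\frac{1+q'_0}2\sum_{i\ge1}q'_1\cdots q'_{i-1}(1-q'_i)F(v_i).
\end{equation}
Telescoping gives $\langle AG,DG'\rangle=-\langle DG,AG'\rangle$. So $2R_s-1=(A+D/s)J^{-1}$ is orthogonal, and $R_s$ is a normal contraction that preserves $m$. We also have the resolvent identity
\begin{equation}\label{eq.res}
\delta R_s-sR_\delta=(\delta-s)R_sR_\delta .
\end{equation}
Since $A$ preserves parity and $D$ reverses it, the images under $J$ of odd and of even functions are orthogonal. Call the first image $\cH_1$. It is orthogonal to $1=J1$. The orthogonal projection onto it is
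\[
\Pi=\Pi_+-\iota R_s ,
\]
as one checks on the two images.

A real $1$-chain $j$ is an odd function on oriented edges. We associate to it the vector $\hat j=J(j/4\nu)\in\cH_1$, so that
\begin{equation}\label{eq.jhat}
\Pi_-\hat j(v)=\frac{j(e_1)+j(e_0)}{8\nu_v},\qquad\Pi_+\hat j(v)=\frac{j(e_0)-j(e_1)}{4s\nu_v\nu_v'} .
\end{equation}
For $0\le z<1$ put $\Lambda_z=(1-zP)\Pi_-+(1-zP)^{-1}\Pi_+$ and $B_z(j)=\langle\hat j,\Lambda_z\hat j\rangle$. Since $P^2=1$ on even functions,
\begin{equation}\label{eq.Bz}
B_z(j)=\langle\Pi_-\hat j,(1-zP)\Pi_-\hat j\rangle+\frac1{1+z}\Big\|\frac{1-P}2\Pi_+\hat j\Big\|^2+\frac1{1-z}\sum_p\frac{\partial j(p)^2}{32tt'} .
\end{equation}
On cycles, $B_z$ converges as $z\to1$ to a form $B$, which is positive definite because $|\alpha_p|<1$. Regard a function $u$ on regions as a $2$-chain, so that $j=\partial u$ is its jump from right to left. Along $k$ we have $j(e_1)+j(e_0)=4u_1$ and $j(e_1)-j(e_0)=\pm4u_{12}$, and similarly along $k'$. Hence $B(\partial u)=Q_1(u)$.

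Let $E_0$ be the projection onto constants, and put $W=R_sP-E_0$. Determinants of forms on chains or cycles are taken in integral bases.

\begin{proposition}\label{prop.markov}
The operator $1-W$ is invertible and
\[
\zeta_q=\frac{\det(1-W)}{s^2|m|}\cdot\frac{\det L}{\det B}.
\]
Moreover $\cC=\Pi\big(1-P(1-W)^{-1}\iota\big)\Pi$ inverts $B$. That is, $\cC w=\hat j$, where $j$ is the cycle with $B(j,j')=\langle w,\hat j'\rangle$ for all cycles $j'$. In particular $\cC$ is symmetric and non-negative.
\end{proposition}

\begin{proof}
We have $(1-zP\Pi_+)(\Lambda_z-1)=zP\iota$ and $\iota\Pi=\Pi_+-R_s$. Therefore
\begin{equation}\label{eq.key}
(1-zP\Pi_+)\big(1+(\Lambda_z-1)\Pi\big)=1-zPR_s .
\end{equation}
Taking determinants gives
\[
(1-z^2)^{n_0}\,\frac{\det B_z}{\det B_0}=(1-z)\det(1-zW).
\]
Now $B_0(j)=\|\hat j\|^2$ is the sum, over the $2n_0$ positively oriented vectors, of $(j(e_0)-q'j(e_1))^2/(4t(1-q'^2))$. So
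\[
\det B_0=\frac{\prod_c(1-q(c))^2}{\prod_p16tt'\cdot\prod_e(1-q_e^2)} .
\]
The graph is connected, so $\partial$ maps the integral chains onto the sum-zero lattice in $\Z^{n_0}$. On this lattice a form $\sum y_p^2/b_p$ has determinant $\sum b_p/\prod b_p$. Since $\sum_p32tt'=s^2|m|$, formula \eqref{eq.Bz} gives
\[
\det B_z\sim(1-z)^{1-n_0}\,\frac{s^2|m|}{\prod_p32tt'}\,\det B\qquad\text{as }z\to1 .
\]
Combining these with \eqref{eq.zetaq} shows that $\det(1-W)>0$ and proves the formula.

If $w\in\cH_1$ then $\Pi_+w=R_sw+\iota w$. By \eqref{eq.key}, the inverse of $\Pi\Lambda_z\Pi$ on $\cH_1$ maps $w$ to
\[
\Pi(1-zPR_s)^{-1}(1-zP\Pi_+)w=w-z\Pi P(1-zW)^{-1}\iota w ,
\]
where we have used $E_0\iota w=0$. By \eqref{eq.Bz}, these inverses converge to the inverse of $B$ as $z\to1$.
\end{proof}

\subsection{From cycles to boundaries}
It remains to compute $\det L/\det B$. For a $1$-cochain $\beta$ put
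\begin{equation}\label{eq.w}
w_\beta(v)=\frac s{1+t_0'}\sum_{i\ge0}q'_{-1}\cdots q'_{-i}\,\beta(e_{-i}).
\end{equation}
Iterating the recursion for $G(e_0)$ gives $\langle w_\beta,JG\rangle=2\sum\nu_e\beta(e)G(e)$, summed over oriented edges. So $w_\beta\in\cH_1$ and $\langle w_\beta,\hat j\rangle=\beta(j)$.

A closed form $h$ defines a cochain by integration. Let $\bw=(w_{h_1},\dots,w_{h_{2g}})$, where $(h_i)$ is an integral basis of $H^1(X,\R)$. Fix a region $r_0$. For each region $r$ choose a cochain $\beta_r$ such that $\beta_r(\partial u)=u(r)-u(r_0)$ for all $u$, and put $a_r=w_{\beta_r}$.

With $\xi=u(r_0)$ and $F=\widehat{\partial u}$, we have $u(r)=\xi+\langle a_r,F\rangle$. By \eqref{eq.jhat}, $u_{12}=\pm\frac s2m(v)\Pi_+F(v)$ for any $v$ at $p$. Substituting in \eqref{eq.Q2} gives
\[
Q_2=\kappa\,\xi^2+2\xi\langle b,F\rangle+\langle F,NF\rangle
\]
for a number $\kappa$, a function $b$ and a symmetric kernel $N$. If $s$, $|m|$ and the $\|a_r\|_\infty$ are bounded then
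\begin{equation}\label{eq.N}
\kappa=\chi+O(s^2),\qquad b=\sum_r\kappa_ra_r+O(s),\qquad N=\sum_r\kappa_r\,a_r\otimes a_r+O(s),
\end{equation}
uniformly on $\Omega$ and $\Omega^2$.

The map $u\mapsto(\xi,\partial u)$ identifies integer valued functions with pairs consisting of an integer and an integral cycle on which $h_1,\dots,h_{2g}$ vanish. The $h_i$ map the integral cycles onto $\Z^{2g}$. So $\det L$ is the determinant of the form $B+Q_2$ bordered by these $2g$ constraints. Factoring out $B$ gives
\begin{equation}\label{eq.Phi}
\frac{\det L}{\det B}=\det\begin{pmatrix}1+\cC N&\cC b&\cC\bw\\b^T&\kappa&0\\-\bw^T&0&0\end{pmatrix}\quad\text{on }\cH\oplus\R\oplus\R^{2g}.
\end{equation}

The same formula handles the Poincar\'e series. Let $r_x,r_y$ be regions whose closures contain $x,y$, and let $L_\pm$ be the matrix of $Q_1+Q_2\pm u(r_x)u(r_y)$. The perturbation has rank at most two, so
\begin{equation}\label{eq.pm}
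\det L_+-\det L_-=2L^{-1}(r_x,r_y)\det L .
\end{equation}
Formula \eqref{eq.Phi} holds for $L_\pm$ after adding $\pm1$ to $\kappa$, $\pm\frac12(a_{r_x}+a_{r_y})$ to $b$, and the symmetric part of $\pm a_{r_x}\otimes a_{r_y}$ to $N$.

All of these determinant identities are between rational functions of $s$. They therefore hold for complex $s$ as well.

\section{Passing to the limit}\label{sec.limit}

We now apply Section \ref{sec.det} to the multicurves $\nu_n$, in either setting, assuming (C1)--(C3). Write $\zeta_n(s)=\zeta_q$ and $\eta_n(s)=L^{-1}(r_x,r_y)$. We always let $n\to\infty$ first. Thus a quantity is $o(1)$ if $\lim_{s\to0}\limsup_{n\to\infty}$ of its size is $0$, and $O(1)$ if this iterated upper limit is finite.

We choose $\beta_r$ as follows. Join $r_0$ to $r$ by a path in general position made of a bounded number of geodesic segments, each inside a triangle. Let $\beta_r'$ be the signed crossing number with this path. It is defined on chords as well as on edges. Put $h_r(v)=\int\beta_r'\,d\mu_v$. In setting (E) this is $0$, by symmetry under reversal. In setting (T) it is linear in $v\in\R^2$, so $h_r$ is a bounded combination of $\re\omega$ and $\im\omega$. Closed forms vanish on boundaries, so we may take $\beta_r=\beta_r'-h_r$.

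\subsection{Uniform bounds}
The following is classical Fredholm theory.

\begin{lemma}\label{lem.fredholm}
Let $W$ be an operator on functions on a finite set with a measure. Suppose that the total mass, $|\tr W|$, the norm of $W$ on $L^\infty$ and the kernel of $W^2$ are all bounded by $C$. Then there is $C'$, depending only on $C$, such that $|\det(1-W)|\le C'$ and $(1-W)^{-1}$ has norm at most $C'/|\det(1-W)|$ on $L^\infty$. The same holds on $L^2$ if $W$ has norm at most $C$ there.
\end{lemma}

\begin{proof}
Write $(1-W)e^W=1+U$. Then $U=\varphi(W)W^2$ with $\varphi$ entire, so $U$ has a bounded kernel. Fredholm's series and Hadamard's inequality bound both $\det(1+U)=e^{\tr W}\det(1-W)$ and the kernel of $\det(1+U)\big((1+U)^{-1}-1\big)$.
\end{proof}

For two chords, put $\Theta(\sigma,\sigma')=1-\theta/\pi$ if they cross at angle $\theta$, and $\Theta(\sigma,\sigma')=0$ if they do not cross. Let $K_s=R_sPR_s$.

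\begin{lemma}\label{lem.bounds}
Let $s$ range over $(0,1]$, or over a compact subset of $\re s>0$. For large $n$, the norm of $R_s$ on $L^\infty$, the kernel of $K_s$, the trace of $R_sP$, and the functions $w_{h_i}$ and $a_r$ are uniformly bounded.
\end{lemma}

\begin{proof}
For large $n$ we have $|q_c|\le e^{-\nu_c\re s/2}$ and $|1-q_c|\le|s|\nu_c$. Also $|s|/\re s$ is bounded. The bound on $R_s$ follows from \eqref{eq.R}. The remaining bounds use the fact that a ray has $O(1+T)$ chords within $d_n$-length $T$. With \eqref{eq.w}, this bounds $w_{h_i}$ and $a_r$.

Multiplying out \eqref{eq.R} and dividing by $m_n(v')$ gives
\begin{equation}\label{eq.K}
K_s(v,v')=\frac{s^2}2\sum\Theta\cdot\Xi .
\end{equation}
The sum is over the crossings of the forward ray of $v$ with the backward ray of $v'$. If a crossing occurs at $d_n$-lengths $\tau,\tau'$ along the rays, then $\Xi=O(e^{-(\tau+\tau')\re s/2})$. Moreover $\Xi-e^{-s(\tau+\tau')}\to0$ uniformly as $n\to\infty$, unless the crossing is the initial point of a ray. Two chords cross at most once, so the kernel is bounded.

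Finally, $\tr(R_sP)$ is a sum over the returns of a ray to its initial crossing along the other strand. A return after length $\tau$ on the curve $c$ contributes $O(|s|\nu_ce^{-\tau\re s/2})$. So the returns that start on a given chord contribute $O(\nu_c)$, and $\bar\nu_n$ has bounded mass.
\end{proof}

\subsection{The limiting kernel}
Put $K_0(v,v')=\frac12\iint\Theta\,d\mu_v\,d\mu_{v'}$. In setting (E), the crossing pairs of chords have $\bar\nu\times\bar\nu$ mass $|m|$, and $\Theta$ has mean $1/2$ on them. So $K_0=1/|m|$. In setting (T),
\[
K_0(v,v')=\frac{(1-\theta/\pi)\sin\theta}{2\Area(X)},\qquad\theta=\angle(v,v').
\]
In both cases $K_0=\sum_l\lambda_l\,\psi_l\otimes\overline{\psi_l}$, with $\psi_0=|m|^{-1/2}$ and $\lambda_0=1$. In setting (E) there are no other terms. In setting (T), $\psi_l(v)=|m|^{-1/2}e^{\mathrm il\arg v}$ for $l\in\Z$, and
\[
\lambda_l=\int_0^\pi\Big(1-\frac\theta\pi\Big)\sin\theta\cos l\theta\,d\theta=\begin{cases}1/4&\text{if }l=\pm1,\\1/(1-l^2)&\text{otherwise}.\end{cases}
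\]
Hence $\Delta=\prod_{l\ne0}(1-\lambda_l)$ equals $1$ in setting (E) and $9/4$ in setting (T). We restrict $K_0$ and the $\psi_l$ to $\Omega$. The $\psi_l$ are fixed by $R_s$, and they become orthonormal as $n\to\infty$.

The next proof counts crossings by integrating against empirical measures, as in the work of Lalley \cite{Lalley}.

\begin{lemma}\label{lem.equi}
There are sets $\Omega'\subset\Omega$ with $m_n(\Omega\setminus\Omega')=o(1)$ such that $K_s-K_0=o(1)$ uniformly on $\Omega'\times\Omega'$, and $a_r=o(1)$ uniformly on $\Omega'$ and in $r$.
\end{lemma}

\begin{proof}
The measures $\mu^\pm_{s,v}$ have bounded mass. Metrise the weak topology, and let $f_s(v)$ be the sum of their distances to $\mu_v$. This function is bounded and is continuous $m$-almost everywhere. By \eqref{eq.approx} and (C2), $\int f_s\,dm_n=o(1)$. So we can choose $\Omega'$ with $f_s=o(1)$ on it.

In \eqref{eq.K} we may discard the initial chords and measure $\tau,\tau'$ to the ends of chords, at a cost of $O(s)$. Together with \eqref{eq.approx}, and the same reasoning for \eqref{eq.w}, this gives
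\[
K_s(v,v')=\tfrac12\iint\Theta\,d\mu^+_{s,v}\,d\mu^-_{s,v'}+o(1),\qquad w_{\beta'_r}(v)=\int\beta'_r\,d\mu^-_{s,v}+o(1)
\]
uniformly. Similarly $w_{h_r}(v)=h_r(v)+o(1)$.

The function $\Theta$ is continuous except at pairs of chords with a common endpoint. The crossing number of a chord with a segment is jointly continuous except when the chord passes through an end of the segment or a vertex. By (C1), these exceptional sets are null for the measures $\mu_v\times\mu_{v'}$ and $\mu_v$. The measures $\mu_v$ and the segments range over compact sets. So on $\Omega'$ we may replace $\mu^\pm_{s,v}$ by $\mu_v$ with a uniform error $o(1)$.
\end{proof}

Call a family of vectors $F=F_{s,n}\in\cH$ \emph{slow} if $\|F\|=O(1)$ and $\|F-R_\delta F\|=o(1)$ for each fixed $\delta\in(0,1]$.

\begin{lemma}\label{lem.slow}
If $F$ and $F'$ are slow then $\langle F',(P-K_0)F\rangle=o(1)$ and $\|(R_sP-K_0)F\|=o(1)$.
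\end{lemma}

\begin{proof}
As $R_\delta$ is normal, $\|F'-R_\delta^*F'\|=o(1)$. So $\langle F',PF\rangle=\langle F',K_\delta F\rangle+o(1)$. By Lemmas \ref{lem.bounds} and \ref{lem.equi}, the Hilbert--Schmidt norm of $K_\delta-K_0$ is arbitrarily small for small $\delta$ and large $n$. This proves the first claim.

By \eqref{eq.res}, $(1-R_\delta)R_s=\frac s\delta R_\delta(1-R_s)$ has norm at most $s/\delta$. These operators are normal and commute, so $(1-R_\delta)R_s^*$ has the same norm. Hence $R_s^*F''$ is slow for every family of unit vectors $F''$. Since $R_sK_0=K_0$, the second claim follows from the first.
\end{proof}

\begin{proposition}\label{prop.detW}
We have $\det(1-W)=\Delta+o(1)$. The operators $(1-W)^{-1}$ and $\cC$ have norm $O(1)$ on both $L^2$ and $L^\infty$.
\end{proposition}

\begin{proof}
Let $U$ be a Markov matrix that preserves $m_n$. Then $\tr((K_s-K_0)U)$ is the integral of $K_s-K_0$ against a measure on $\Omega^2$ whose marginals are both $m_n$. By Lemmas \ref{lem.bounds} and \ref{lem.equi} it is $o(1)$.

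Take $U=P(R_sP)^{i-2}$ and apply Lemma \ref{lem.slow} to the slow vectors $\psi_l$. As $\sum|\lambda_l|<\infty$, we obtain
\[
\tr\big((R_sP)^i\big)=\sum_l\lambda_l^i+o(1)\qquad\text{for }i\ge2 .
\]
Taking $U=1$ gives $\tr K_s=\sum\lambda_l+o(1)$. By \eqref{eq.res}, the derivative of $R_\delta/\delta$ is $-R_\delta^2/\delta^2$. So
\[
\tr(R_sP)=s\tr(R_1P)+s\int_s^1\tr K_\delta\,\frac{d\delta}{\delta^2}=\sum_l\lambda_l+o(1).
\]
Thus every Taylor coefficient of $\det(1-zW)$ converges to that of $\prod_{l\ne0}(1-z\lambda_l)$. Since $W^2=K_sP-E_0$, Lemmas \ref{lem.fredholm} and \ref{lem.bounds} bound these determinants on $|z|\le2$. They therefore converge at $z=1$. The bounds on the norms follow from Lemma \ref{lem.fredholm}.
\end{proof}

\subsection{The Euler characteristic}
Let $M=\bw^T\cC\bw$. This $2g\times2g$ matrix is positive definite, because the $h_i$ are independent on cycles.

\begin{proposition}\label{prop.euler}
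We have
\[
\zeta_n(s)=\big(\Delta\chi+o(1)\big)\frac{\det M}{s^2|m|}\quad\text{and}\quad\eta_n(s)=\frac1\chi+o(1).
\]
\end{proposition}

\begin{proof}
By Lemmas \ref{lem.bounds} and \ref{lem.equi}, $\|a_r\|=o(1)$ uniformly in $r$. As $\sum|\kappa_r|=|\chi|$, \eqref{eq.N} shows that $\|b\|$ and the Hilbert--Schmidt norm of $N$ are $o(1)$. Since $\cC$ is bounded on $L^\infty$ and on $L^2$,
\[
\tr(\cC N)=\sum_r\kappa_r\langle a_r,\cC a_r\rangle+O(s)=o(1).
\]
Hence $\det(1+\cC N)=1+o(1)$. The Schur complement of this block in \eqref{eq.Phi} is
\[
\begin{pmatrix}\kappa-b^T\cC'b&-b^T\cC'\bw\\\bw^T\cC'b&\bw^T\cC'\bw\end{pmatrix},\qquad\cC'=\cC^{1/2}\big(1+\cC^{1/2}N\cC^{1/2}\big)^{-1}\cC^{1/2}.
\]
The columns of $\cC^{1/2}\bw M^{-1/2}$ are orthonormal. So multiplying this matrix on both sides by $\operatorname{diag}(1,M^{-1/2})$ gives $\operatorname{diag}(\chi,1,\dots,1)+o(1)$. Therefore $\det L/\det B=(\chi+o(1))\det M$, and the first claim follows from Propositions \ref{prop.markov} and \ref{prop.detW}.

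The same argument gives $\det L_\pm/\det B=(\chi\pm1+o(1))\det M$. The second claim now follows from \eqref{eq.pm}.
\end{proof}

\subsection{Analytic continuation}

\begin{proposition}\label{prop.cont}
The functions $\zeta_n$ and $\zeta_n\eta_n$ converge locally uniformly on $\re s>0$. Their limits extend $\zeta$ and $\zeta\eta_{x,y}$.
\end{proposition}

\begin{proof}
These functions are holomorphic on $\re s>0$, by \eqref{eq.zetaq} and \eqref{eq.pm}. For large real $s$ they converge to $\zeta$ and $\zeta\eta_{x,y}$, by Lemma \ref{lem.inverse}, Proposition \ref{prop.bass}, \eqref{eq.approx} and dominated convergence. By Vitali's theorem it is enough to show that every subsequence has a locally bounded subsequence.

The holomorphic functions $\det(1-W)$ are locally bounded, by Lemmas \ref{lem.fredholm} and \ref{lem.bounds}. Pass to a convergent subsequence. By Proposition \ref{prop.detW} the limit is not identically zero. On a circle that avoids its zeros, $\cC$ is uniformly bounded on $L^\infty$ for large $n$. There the matrix in \eqref{eq.Phi} is the identity plus a bounded kernel on $\Omega$ with $2g+1$ points added, so Hadamard's inequality bounds its determinant. The same is true for $L_\pm$. By Proposition \ref{prop.markov}, $\zeta_n$ and $\zeta_n\eta_n$ are bounded on the circle, and by the maximum principle they are bounded inside it.
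\end{proof}

\subsection{The variance}
Let $H=H^1(X,\R)$ in setting (E), and $H=H_0$ in setting (T).

\begin{proposition}\label{prop.M}
Suppose that $\nu$ has unbounded variance. Then $\det M/\det(V_s|_H)$ equals $1+o(1)$ in setting \textup{(E)} and $(4\pi/3)^2+o(1)$ in setting \textup{(T)}.
\end{proposition}

\begin{proof}
The process $h_T$ has stationary increments. So there is a positive spectral measure $\rho_h$ with $\int h_T^2\,dm=\int|e^{\mathrm iT\xi}-1|^2\xi^{-2}\,d\rho_h(\xi)$. It follows that
\[
V_s(h)=\int\frac{s^2}{s^2+\xi^2}\,d\rho_h(\xi)=\Big\|s^2\int_0^\infty e^{-sT}h_T\,dT\Big\|^2_{L^2(m)} .
\]
By \eqref{eq.w} and \eqref{eq.approx}, $w_h(v)+s^2\int_0^\infty e^{-sT}h_T(-v)\,dT$ tends to $0$ uniformly on $\Omega$ as $n\to\infty$. This integral is bounded and is continuous $m$-almost everywhere. Hence $\|w_h\|^2\to V_s(h)$.

For $h\in H$ we also have $\langle w_h,\psi_l\rangle\to0$ for every $l$. In setting (E) this holds because $w_h\in\cH_1$. In setting (T) the limit is $\int h(v)\psi_l\,dm$, up to conjugation, and this vanishes because $\int h\wedge\omega=0$. So $\|K_0\iota w_h\|\to0$ as $n\to\infty$.

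Unbounded variance forces $\int\xi^{-2}\,d\rho_h=\infty$ for $h\ne0$. By monotone convergence and compactness,
\begin{equation}\label{eq.big}
V_s(h)/s^2\to\infty\quad\text{uniformly for }|h|=1,
\end{equation}
where $|\cdot|$ is a fixed norm on $H^1(X,\R)$. For each $s$ take a basis of $H$ that is orthonormal for $V_s$. Its elements satisfy $s|h|\to0$. By \eqref{eq.w}, $w_h$ changes by $O(s|h|(1+T))$ along a $d_n$-length $T$. So the corresponding vectors $w_h$ and $\iota w_h$ are slow. Lemma \ref{lem.slow} gives $W\iota w_h=o(1)$, and then, for every slow $w'\in\cH_1$,
\[
\langle w',\cC w_h\rangle=\langle w',w_h\rangle-\langle w',P\iota w_h\rangle+o(1)=\langle w',w_h\rangle+o(1).
\]
So in this basis the block of $M$ on $H$ is the identity plus $o(1)$. This settles setting (E).

In setting (T), the symplectic complement of $H_0$ has the symplectic basis $\re\omega/\sqrt{\Area(X)}$, $\im\omega/\sqrt{\Area(X)}$. For these two forms $w_h=h(v)+o(1)$. The two functions $h(v)$ are odd, lie in the span of $\psi_{\pm1}$, and are orthogonal in $L^2(m)$ with squared norm $\pi$. Their cross terms with the basis of $H_0$ are $o(1)$, by the last display. Since $\lambda_{\pm1}=1/4$, Lemma \ref{lem.slow} gives $(1-W)^{-1}\iota w_h=-\frac43w_h+o(1)$, and hence $\langle w',\cC w_h\rangle=\frac43\langle w',w_h\rangle+o(1)$. This block of $M$ is therefore $4\pi/3$ times the identity, plus $o(1)$.
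\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.current}]
Proposition \ref{prop.cont} gives the extensions. It also shows that $\eta_n\to\eta_{x,y}$ off the zeros of $\zeta$. By Proposition \ref{prop.euler}, $\eta_{x,y}(s)\to1/\chi$ as $s\to0$ off this discrete set. So $\eta_{x,y}$ has no small positive poles, and the limit holds without restriction. The asymptotic for $\zeta$ follows from Propositions \ref{prop.euler}, \ref{prop.cont} and \ref{prop.M}, as $\Delta=1$ and $|m|=4i(\nu,\nu)$.
\end{proof}

\section{Translation surfaces}\label{sec.flat}

We first check the three properties from Section \ref{sec.currents}.

\begin{lemma}\label{lem.flat}
Every translation surface satisfies \textup{(C1)}, \textup{(C2)} and \textup{(C3)}.
\end{lemma}

\begin{proof}
Property (C1) is clear. By the theorem of Kerckhoff, Masur and Smillie \cite{KMS}, the straight line flow is uniquely ergodic in almost every direction. With Birkhoff's theorem this gives (C2).

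For (C3) we argue as in \cite{BGKT}. Let $v$ point in a uniquely ergodic direction with no saddle connections. By Masur \cite{Masur}, the directions of cylinders are dense. So there are non-singular closed geodesics $c_i$ whose directions tend to that of $v$. Consider the counting measure on the chords of $c_i$, divided by $\ell(c_i)$. A limit point of these measures has no atoms, as an atom would produce a closed path in the direction of $v$. It is therefore an invariant transverse measure for this direction, and so equals $\mu_v$.

The measure $\bar\nu$ is a limit of finite positive combinations of such $\mu_v$, symmetric under reversal. Hence it is a limit of weighted unions of non-singular closed geodesics. Moving these slightly within their cylinders avoids the vertices and removes any triple points.
\end{proof}

\subsection{Unbounded variance}

\begin{proposition}\label{prop.unbounded}
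Every translation surface has unbounded variance.
\end{proposition}

\begin{proof}
Let $X_{t,\theta}$ be the surface obtained by contracting the direction $\theta$ by $e^{-t}$ and expanding the perpendicular direction by $e^t$. Let $\|h\|_{t,\theta}$ be the Hodge norm on it. Let $\epsilon=\epsilon(t,\theta)$ be the minimum of $1$ and the length of its shortest saddle connection. We use two known facts.
\begin{enumerate}
\item For $h\ne0$, the function $\log\|h\|_{t,\theta}$ is subharmonic on the Teichm\"uller disc \cite[\S3]{Forni}. Hence its average over $\theta$ is at least its value at $t=0$.
\item We have $\sup_{t\ge0}\int\epsilon(t,\theta)^{-1}\,d\theta<\infty$ \cite[Theorem 5.2]{EM}.
\end{enumerate}

Suppose that $h\ne0$ and that $h_T$ is bounded in $L^2(m)$. A bounded cocycle in a Hilbert space is a coboundary, so $h_T=f\circ\phi_T-f$ for some $f\in L^2(m)$. Write $f_\theta=f(\cdot,\theta)$, and let $\tilde h$ be a primitive of $h$ on $\tX$. For almost every $\theta$, the function $\Psi=\tilde h-f_\theta$ on $\tX$ is invariant under the flow in direction $\theta$, and $\Psi\circ\gamma=\Psi+h(\gamma)$. Put
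\[
\varpi=\varpi(t,\theta)=e^{-t}+\sup_{|r|\le e^{-t}}\|f_\theta\circ\phi_r^\perp-f_\theta\|_{L^1(X)},
\]
where $\phi^\perp$ is the flow on $X$ in the perpendicular direction. By dominated convergence, $\int\varpi\,d\theta\to0$ as $t\to\infty$.

In the universal cover of $X_{t,\theta}$, take a square of side $\epsilon/100$, with sides in the two directions and centre at distance at least $\epsilon/20$ from the singularities. It embeds in $X_{t,\theta}$. Translate it by at most $\epsilon/100$. The mean of $\Psi$ over the square does not change if the translation is in direction $\theta$. It changes by $O(\epsilon^{-2}\varpi)$ if the translation is perpendicular.

An essential closed curve $\gamma$ of length $T$ in $X_{t,\theta}$ has $T\ge\epsilon$. It is homotopic to a curve of length $O(T)$ that stays $\epsilon/10$ away from the singularities. We can carry the square around this curve in $O(T/\epsilon)$ such translations. So $|h(\gamma)|\le\Lambda T$ with $\Lambda=C\epsilon^{-3}\varpi$, where $C$ does not depend on $t$, $\theta$ or $\gamma$.

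Fix a point $o$. The function $x\mapsto\inf_\gamma\big(h(\gamma)+\Lambda\,d_{t,\theta}(x,\gamma o)\big)$ is then finite and $\Lambda$-Lipschitz, and its differential represents $h$. So $\|h\|_{t,\theta}\le\Lambda\sqrt{\Area(X)}$. By (2) and Jensen's inequality, the average of $\log\|h\|_{t,\theta}$ over $\theta$ tends to $-\infty$. This contradicts (1).
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{thm.eta} and \ref{thm.zeta}]
By Lemma \ref{lem.flat}, Section \ref{sec.limit} applies. The extensions and the limit of $\eta_{x,y}$ follow as for Theorem \ref{thm.current}. Propositions \ref{prop.euler}, \ref{prop.cont}, \ref{prop.M} and \ref{prop.unbounded} give
\[
\zeta(s)\sim\frac94\Big(\frac{4\pi}3\Big)^2\frac{\chi}{2\pi\Area(X)}\,\frac{\det(V_s|_{H_0})}{s^2}=\frac{2\pi\chi}{\Area(X)}\,\frac{\det(V_s|_{H_0})}{s^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.order}]
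(1) The core curves of cylinders span a rational subspace of $H_1(X,\R)$. It contains the limits of $[c_i]/\ell(c_i)$ from the proof of Lemma \ref{lem.flat}, and so it contains the Poincar\'e duals of $\re\omega$ and $\im\omega$. If it were proper, some non-zero integral class $\gamma$ would have zero intersection with it, and then $\int_\gamma\omega=0$. So there are finitely many cylinders whose core curves span.

The vectors that stay in a given cylinder for time $T$ have measure at least $c/T$ for large $T$. On them, $|h_T|\ge cT|h(\text{core})|-O(|h|)$. Hence $\int h_T^2\,dm\ge c'T|h|^2$ for large $T$, and $V_s(h)\ge c''s|h|^2$ for small $s$. Now apply Theorem \ref{thm.zeta}.

(2) The Eierlegende Wollmilchsau is the cover of the square torus with deck group the quaternion group, branched over one point. We use the following facts \cite{HS,MY}. Every corner of a square is singular, and the Veech group is $\mathrm{SL}_2(\Z)$. The affine group acts on $H_0$ through a finite group. The central deck transformation $\tau$ commutes with the affine group, fixes the singularities, preserves every cylinder and acts as $-1$ on $H_0$.

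Represent each $h\in H_0$ by a form with $\tau^*h=-h$. For a saddle connection $\sigma$ we have $2\int_\sigma h=h(\sigma-\tau\sigma)$. There are finitely many affine orbits of saddle connections, so this takes finitely many values. Also $h$ vanishes on core curves, and the boundary of a cylinder consists of boundedly many saddle connections. So $h$ has uniformly bounded integral along any chain of saddle connections that follows the boundary of a cylinder.

Develop a straight segment of length $T\ge2$ into the plane. We may assume that its slope lies in $[-1,1]$. Consider the upper convex hull of the lattice points vertically below it. There are no lattice points between the hull and the segment, so the strip between them lifts to $X$, and each side of the hull lifts to a chain as above.

The hull has $O(\log T)$ vertices, by the following argument from \cite{HL}. Suppose that two vertices $z,z'$ are horizontally closer to each other than to the ends of the segment, and that $z$ is at least as far below the segment as $z'$. Then $2z-z'$ also lies below the segment, so $z$ is not a vertex.

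Hence $|h_T|=O(|h|\log T)$, and $V_s(h)=O(|h|^2s^2\log^2(1/s))$. Together with \eqref{eq.big} and $\dim H_0=4$, this gives $\det(V_s|_{H_0})=s^{8+o(1)}$. Theorem \ref{thm.zeta} completes the proof.
\end{proof}

\begin{thebibliography}{BGKT98}

\bibitem[Bas92]{Bass} H. Bass, \emph{The Ihara--Selberg zeta function of a tree lattice}, Internat. J. Math. 3 (1992).

\bibitem[BCDS23]{BCDS} L. B\'enard, Y. Chaubet, N. V. Dang and T. Schick, \emph{Combinatorial zeta functions counting triangles}, arXiv:2303.11226.

\bibitem[Bon88]{Bonahon} F. Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988).

\bibitem[BGKT98]{BGKT} M. Boshernitzan, G. Galperin, T. Kr\"uger and S. Troubetzkoy, \emph{Periodic billiard orbits are dense in rational polygons}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem[Can26]{Cantrell} S. Cantrell, \emph{A local limit theorem for singularity visits on translation surfaces}, arXiv:2611.01060.

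\bibitem[CaP25]{CP} S. Cantrell and M. Pollicott, \emph{Counting statistics for geodesics on flat surfaces}, arXiv:2503.13091.

\bibitem[Cha22]{Chaubet} Y. Chaubet, \emph{Poincar\'e series for surfaces with boundary}, Nonlinearity 35 (2022).

\bibitem[CoP20]{ColP1} P. Colognese and M. Pollicott, \emph{Volume growth for infinite graphs and translation surfaces}, Contemp. Math. 744 (2020).

\bibitem[CoP21]{ColP2} P. Colognese and M. Pollicott, \emph{The growth and distribution of large circles on translation surfaces}, arXiv:2107.14058.

\bibitem[DR20]{DR} N. V. Dang and G. Rivi\`ere, \emph{Poincar\'e series and linking of Legendrian knots}, arXiv:2005.13235.

\bibitem[DLR10]{DLR} M. Duchin, C. Leininger and K. Rafi, \emph{Length spectra and degeneration of flat metrics}, Invent. Math. 182 (2010).

\bibitem[DZ17]{DZ} S. Dyatlov and M. Zworski, \emph{Ruelle zeta function at zero for surfaces}, Invent. Math. 210 (2017).

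\bibitem[EbM26]{EbM} J. N. Eberhardt and C. Mautner, \emph{Koszul duality and determinant formulas for affine hyperplane arrangements}, arXiv:2611.13050.

\bibitem[EM01]{EM} A. Eskin and H. Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems 21 (2001).

\bibitem[For02]{Forni} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

\bibitem[Fri86]{Fried} D. Fried, \emph{Fuchsian groups and Reidemeister torsion}, Contemp. Math. 53 (1986).

\bibitem[GLP13]{GLP} P. Giulietti, C. Liverani and M. Pollicott, \emph{Anosov flows and dynamical zeta functions}, Ann. of Math. 178 (2013).

\bibitem[Had18]{Hadfield} C. Hadfield, \emph{Zeta function at zero for surfaces with boundary}, arXiv:1803.10982.

\bibitem[HL83]{HL} A. C. Hayes and D. G. Larman, \emph{The vertices of the knapsack polytope}, Discrete Appl. Math. 6 (1983).

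\bibitem[HS08]{HS} F. Herrlich and G. Schmith\"usen, \emph{An extraordinary origami curve}, Math. Nachr. 281 (2008).

\bibitem[HK84]{HK} F. Hofbauer and G. Keller, \emph{Zeta-functions and transfer-operators for piecewise linear transformations}, J. Reine Angew. Math. 352 (1984).

\bibitem[HT26]{HT} T. Humbert and Z. Tao, \emph{Generic twisted Pollicott--Ruelle resonances and zeta function at zero}, arXiv:2602.12166.

\bibitem[KMS86]{KMS} S. Kerckhoff, H. Masur and J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).

\bibitem[Lal14]{Lalley} S. Lalley, \emph{Statistical regularities of self-intersection counts for geodesics on negatively curved surfaces}, Duke Math. J. 163 (2014).

\bibitem[Mas86]{Masur} H. Masur, \emph{Closed trajectories for quadratic differentials with an application to billiards}, Duke Math. J. 53 (1986).

\bibitem[MY10]{MY} C. Matheus and J.-C. Yoccoz, \emph{The action of the affine diffeomorphisms on the relative homology group of certain exceptionally symmetric origamis}, J. Mod. Dyn. 4 (2010).

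\bibitem[OS18]{OS} B. Okun and R. Scott, \emph{Growth series of CAT(0) cubical complexes}, arXiv:1812.07755.

\bibitem[Ota90]{Otal} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990).

\bibitem[Rat73]{Ratner} M. Ratner, \emph{The central limit theorem for geodesic flows on $n$-dimensional manifolds of negative curvature}, Israel J. Math. 16 (1973).

\bibitem[Var93]{Varchenko} A. Varchenko, \emph{Bilinear form of real configuration of hyperplanes}, Adv. Math. 97 (1993).

\bibitem[Zor97]{Zorich} A. Zorich, \emph{Deviation for interval exchange transformations}, Ergodic Theory Dynam. Systems 17 (1997).

\end{thebibliography}

\end{document}
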